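\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Sharp asymptotics of the lattice free field above a hard wall in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\{X(x):x\in\Z^d\}$, $d\ge3$, be the lattice free field and let $D$ be a bounded convex domain. We consider the event that $X\ge0$ on $ND$, as $N\to\infty$. Its probability and the height of the conditioned field have been known to leading order since the work of Bolthausen, Deuschel and Zeitouni. We show that both are given by one deterministic convex problem, with errors smaller by a power of $N$. From this we obtain the logarithm of the probability up to $o(N^{d-2})$, including a term given by the entropy of the equilibrium measure of $D$. We also obtain the height up to $o(1/\sqrt{\log N})$; its profile is the solution of $\Delta W=e^W$ that blows up on $\partial D$.
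\end{abstract}

\section{Introduction}\label{s.intro}

Let $\{X(x):x\in\Z^d\}$, $d\ge3$, be the lattice free field, normalized to have unit variance. For a bounded domain $D\subset\R^d$, let $\Omega_N$ be the event that $X\ge0$ at all lattice points of $N\overline D$. The basic result on this event is due to Bolthausen, Deuschel and Zeitouni \cite{BDZ}, who proved, for the cube, that
\begin{equation}\label{bdz}
-\log\pr(\Omega_N)=2\kappa\Cp(D)\,N^{d-2}\log N\,(1+o(1))
\end{equation}
as $N\to\infty$. Here $\Cp(D)$ is the Newtonian capacity and $\kappa$ is a lattice constant. They also showed that, given $\Omega_N$, the field is lifted to the height $(2+o(1))\sqrt{\log N}$. This is the entropic repulsion of an interface by a wall; see \cite{LM} for its origins and \cite{Vel} for a survey.

Deuschel and Giacomin \cite{DG} proved that the conditioned field converges to the free field once a suitable height $a_N$ is subtracted. They identify $a_N$ up to a factor $1+o(1)$, which leaves an uncertainty much larger than the fluctuations of the field. Later work has carried the leading-order theory to other fields. Dembo and Mukherjee \cite{DM} found the order of decay for processes on the line with non-summable correlations, and Feldheim, Feldheim and Muirhead \cite{FFM} recently treated general stationary Gaussian fields with a spectral singularity at the origin. Sharp results exist on the binary tree \cite{FHL}, where the mechanism is different. On $\Z^d$, $d\ge3$, two questions have, to our knowledge, remained open: what are the terms that follow \eqref{bdz}, and at what height does the conditioned field lie?

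We answer both questions for convex $D$, which includes the cube. The leading term in \eqref{bdz} is followed by a term of order $N^{d-2}\log\log N$ and by a term of order $N^{d-2}$, which depends on $D$ through more than its capacity. The height is $2\sqrt{\log N}+o(1)$, and we compute its corrections of orders $\log\log N/\sqrt{\log N}$ and $1/\sqrt{\log N}$. Both results follow from a reduction to a deterministic problem, whose relative error is a negative power of $N$.

The plan of the reduction is taken from Arendarczyk and D\c{e}bicki \cite{AD}, who studied the supremum of a stationary Gaussian process over an independent random interval. They first prove an exponential law for the absence of high exceedances, by comparison with independent copies on blocks, discarding short gaps between the blocks for the upper bound. Then they integrate this law against the distribution of the random horizon. In our problem the independent random input is the long-wave part of the field, which randomizes the level instead of the horizon. Since $\pr(\Omega_N)$ is extremely small, the additive errors of the normal comparison lemma are too large. We get the independent blocks from the Markov property, prove the exponential law together with its derivative in the level, and carry out the integration by log-concavity. Splitting off a short-range component and conditioning on a grid are devices that go back to \cite{BDZ}. The analysis of the deterministic problem borrows Modica's treatment of boundary layers \cite{Mod} and the interior bound of Keller and Osserman \cite{Kel,Oss}.

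Section \ref{s.notation} collects the notation and the standard facts that we use. The three theorems are stated in Section \ref{s.results} and proved in Section \ref{s.proofs}.

\section{Notation}\label{s.notation}

Throughout, $d\ge3$ and $D\subset\R^d$ is a bounded open convex set containing the origin. We write
\[
D_N=\Z^d\cap N\overline D,\qquad \Omega_N=\{X(x)\ge0\text{ for all }x\in D_N\},\qquad m_N(x)=\E[X(x)\mid\Omega_N].
\]
The positive constants $c,C$ do not depend on $N$ and may change from line to line.

\medskip\noindent{\it The field.}
Let $\Pi$ be the transition operator of the simple random walk $(S_k)$ on $\Z^d$, and let $p_k$ be the law of $S_k$ when $S_0=0$. Put
\[
G(x)=\sum_{k\ge0}p_k(x),\qquad g=G(0),\qquad r(x)=G(x)/g,\qquad \kappa=g/(2d).
\]
Then $X$ is the centered stationary Gaussian field with covariance function $r$. The usual free field is $\sqrt g\,X$. We have (see \cite{LL})
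\begin{equation}\label{green}
c\le \frac{r(x)}{(1+|x|)^{2-d}}\le C,\qquad \varrho:=\max_{x\ne0}r(x)<1,\qquad p_k(0)\le Ck^{-d/2}.
\end{equation}
In particular $r*\one_{D_N}\le CN^2$ on $\Z^d$.

Let $\Delta_1h(x)=\sum_{y\sim x}(h(y)-h(x))$ and $\En(h)=\kappa\sum_{\{x,y\}:x\sim y}(h(x)-h(y))^2$. Let $\mathcal H$ be the Hilbert space of functions on $\Z^d$ that vanish at infinity and have $\En(h)<\infty$. For finitely supported $f$,
\[
-\kappa\Delta_1(r*f)=f,\qquad \|f\|^2:=\langle f,r*f\rangle=\En(r*f)=\Var\langle f,X\rangle .
\]
If $f\ge0$, then $r*f$ is nonnegative and superharmonic, and it attains its maximum on the support of $f$.

We use two facts about a centered Gaussian vector $Y$ with covariance matrix $\Sigma$. The first is the Cameron--Martin formula
\[
\E\big[e^{\langle f,Y\rangle}J(Y)\big]=e^{\langle f,\Sigma f\rangle/2}\,\E J(Y+\Sigma f),\qquad J\ge0 .
\]
The second is that, for nondegenerate $Y$, the smooth increasing function $b\mapsto\log\pr(Y+b\ge0)$ is concave. This follows from Pr\'ekopa's theorem \cite{Pre}.

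\medskip\noindent{\it The deterministic problem.}
Let $\phi$ be the standard normal density, $\Psi(z)=\int_z^\infty\phi$, and $V=-\log(1-\Psi)$. The function $V$ is positive, decreasing and convex. As $z\to\infty$,
\begin{equation}\label{Psi}
V(z)=\Psi(z)\big(1+O(\Psi(z))\big),\qquad \phi(z)/\Psi(z)=z+O(1/z).
\end{equation}
Define
\[
I_N(h)=\frac12\En(h)+\sum_{x\in D_N}V(h(x)),\qquad h\in\mathcal H .
\]
This functional is continuous, coercive and strictly convex, so it has a unique minimizer $h_N$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
h_N=r*\nu_N,\qquad \nu_N=-V'(h_N)\one_{D_N}=\frac{\phi(h_N)}{1-\Psi(h_N)}\one_{D_N}.
\end{equation}

\medskip\noindent{\it Continuum objects.}
Let $U$ be the equilibrium potential of $D$. It is continuous, equal to $1$ on $\overline D$, harmonic elsewhere, and vanishes at infinity. Put $\Cp(D)=\int|\nabla U|^2$. Since $\partial D$ is Lipschitz, Dahlberg's theorem \cite{Dah} shows that the equilibrium measure $-\Delta U$ has a density $\sigma\in L^2(\partial D)$ with respect to the surface measure $dS$. Thus
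\begin{equation}\label{eq}
\int_{\R^d}\nabla U\cdot\nabla v=\int_{\partial D}v\sigma\,dS
\end{equation}
for continuous $v$ that vanish at infinity and have $\nabla v\in L^2$. In particular $\int_{\partial D}\sigma\,dS=\Cp(D)$.

Finally, let $W$ be the smooth solution of
\begin{equation}\label{liou}
\Delta W=e^W\ \text{ in }D,\qquad W(y)\to+\infty\ \text{ as }y\to\partial D .
\end{equation}
For smooth domains a solution exists by \cite{Kel}. For convex $D$, take the decreasing limit of solutions on an exhaustion by smooth convex domains. The limit blows up on $\partial D$ because it dominates the half-space solution $\log(2/s^2)$, where $s$ is the distance to any supporting hyperplane. Uniqueness follows by comparison with
\[
W^\lambda(y):=W(\lambda y)+2\log\lambda ,
\]
which solves \eqref{liou} in $D/\lambda$.

\section{Main results}\label{s.results}

The first theorem removes all randomness from the problem.

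\begin{Theorem}\label{th.mf}
There is $c>0$ such that, as $N\to\infty$,
\[
-\log\pr(\Omega_N)=I_N(h_N)+O(N^{d-2-c}),\qquad \sup_{x\in\Z^d}|m_N(x)-h_N(x)|=O(N^{-c}).
\]
\end{Theorem}

\begin{Rem}
The first term of $I_N(h)$ is the cost of lifting the field by $h$. The second is the exponent in the Poisson law for the absence of sites below the wall. By Theorem \ref{th.mf}, the minimum of $I_N$ accounts for all contributions of size $N^{d-2}(\log N)^{-k}$, for every $k$. We have not tried to optimize $c$.
\end{Rem}

Evaluating the minimum gives the following refinement of \eqref{bdz}.

\begin{Theorem}\label{th.prob}
As $N\to\infty$,
\begin{align*}
-\frac{\log\pr(\Omega_N)}{\kappa N^{d-2}}={}&\Cp(D)\Big(2\log N-\frac32\log\log N+2-\log\big(4\sqrt{2\pi}\,\kappa\big)\Big)\\
&-2\int_{\partial D}\sigma\log\sigma\,dS+o(1).
\end{align*}
\end{Theorem}

\begin{Rem}
For the unit ball, $\sigma=d-2$ and $\Cp(D)=(d-2)|\partial D|$. For $d=3$ this gives
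\[
-\log\pr(\Omega_N)=4\pi\kappa N\Big(2\log N-\tfrac32\log\log N+2-\log\big(4\sqrt{2\pi}\,\kappa\big)+o(1)\Big).
\]
In general, the terms involving $\sigma$ arise in the proof from a layer of width of order $N/\log N$ along the boundary of $ND$.
\end{Rem}

The last theorem describes the height inside the domain.

\begin{Theorem}\label{th.height}
As $N\to\infty$, uniformly for $x/N$ in compact subsets of $D$,
\[
m_N(x)=2\sqrt{\log N}+\frac{\log\log N-2W(x/N)-\log(\pi\kappa^2/2)+o(1)}{4\sqrt{\log N}} .
\]
\end{Theorem}

\begin{Rem}
Let $D$ be a cube. By \cite{DG}, given $\Omega_N$, the field $X-a_N$ converges weakly to $X$ for some sequence $a_N$. Inequality \eqref{subg} below shows that $X(0)-m_N(0)$ is uniformly sub-Gaussian under the conditioning, so $a_N-m_N(0)\to0$. Hence one can take $a_N=2\sqrt{\log N}$. For the usual free field $\sqrt g\,X$, the centering is $\sqrt{4g\log N}$.
\end{Rem}

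\section{Proofs}\label{s.proofs}

Two lemmas prepare the proofs. The first locates $h_N$ to leading order.

\begin{Lemma}\label{l.apriori}
We have $\max_{\Z^d}h_N\le2\sqrt{\log N}+C$. Moreover, uniformly over lattice points $x$ within distance $\sqrt d$ of $N\overline D$,
\[
h_N(x)=(2+o(1))\sqrt{\log N}.
\]
Consequently $\Psi(h_N)$, $V(h_N)$ and $-V'(h_N)$ all equal $N^{-2+o(1)}$, uniformly over these points.
\end{Lemma}

\begin{proof}
{\it Upper bound.}
Let $z=2\sqrt{\log N}$ and split $\nu_N=f_1+f_2$, where $f_1=\nu_N\one_{\{h_N\le z\}}$. On the support of $f_1$ we have $r*f_1\le h_N\le z$, so $r*f_1\le z$ everywhere. Also $f_2\le-V'(z)\le CN^{-2}$, so $r*f_2\le C$.

{\it Lower bound.}
Test $I_N$ on $2\sqrt{\log N}\,\chi(x/N)$, where $\chi$ is smooth, compactly supported and equal to $1$ on $\overline D$. This gives $I_N(h_N)\le CN^{d-2}\log N$. Fix $\varepsilon\in(0,1)$, and let
\[
z=(2-\varepsilon)\sqrt{\log N},\qquad H=\{y\in D_N:h_N(y)\ge z\}.
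\]
For large $N$ we have $V(z)\ge N^{-2+\varepsilon}$, and hence $|D_N\setminus H|\le CN^{d-\varepsilon}\log N$.

Let $x$ be as in the statement and let $N^{1-\varepsilon/(2d)}\le\rho\le N$. By convexity, the ball $B(x,\rho)$ contains at least $c\rho^d$ points of $D_N$. Since $\rho^d\ge N^{d-\varepsilon/2}$, it also contains at least $c\rho^d$ points of $H$. The function $r*\one_{H\cap B(x,\rho)}$ is harmonic off $H$. By \eqref{green}, it is at least $c\rho^2$ on $B(x,\rho)$, at most $C\rho^2$ everywhere, and at most $CK^{2-d}\rho^2$ outside $B(x,K\rho)$ for $K\ge2$. Fix $K$ large. By optional stopping, the walk started anywhere in $B(x,\rho)$ hits $H$ before leaving $B(x,K\rho)$ with probability at least $c$.

Apply this successively to the radii $(2K)^jN^{1-\varepsilon/(2d)}\le N$. Their number is of order $\log N$, so the walk from $x$ hits $H$ with probability $1-o(1)$, uniformly in $x$. Since $h_N$ is nonnegative and superharmonic, $h_N(x)\ge(1-o(1))z$. Now let $\varepsilon\to0$.
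\end{proof}

Next we introduce the blocks. Let
\[
\ell=\big\lfloor N^{(1-\varrho)^2/d}\big\rfloor,
\]
and let $\Gamma$ be the set of sites with at least one coordinate divisible by $\ell$. The components of $\Z^d\setminus\Gamma$ are called blocks. Write $X=Y+Z$, where $Z$ is the conditional expectation of $X$ given its values on $\Gamma$. By the Markov property (see \cite{Szn}), $Y$ is independent of $Z$, and the restrictions of $Y$ to the blocks are independent copies of one field. Within a block, the covariance of $Y$ is $1/g$ times the Green function of the walk killed on $\Gamma$. Hence
\begin{equation}\label{covY}
0\le\E Y(x)Y(y)\le r(x-y),\qquad 0\le 1-\Var Y(x)\le C\operatorname{dist}(x,\Gamma)^{2-d}.
\end{equation}
We discard short gaps around $\Gamma$ and keep the set
\[
A=\{x\in D_N:\operatorname{dist}(x,\Gamma)\ge\sqrt\ell\},\qquad\text{for which}\quad |D_N\setminus A|\le CN^d\ell^{-1/2}.
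\]
For $b\in\R^A$, put $F(b)=\log\pr(Y+b\ge0\text{ on }A)$. The next lemma is the exponential law for $Y$, together with its derivative. It plays the role of Lemma 4.3 in \cite{AD}.

\begin{Lemma}\label{l.exp}
Let $\tilde\nu=\nabla F(h_N)$, extended by zero outside $A$. Then
\[
F(h_N)=-\sum_{x\in D_N}V(h_N(x))+O(N^{d-2-c}),\qquad \|\tilde\nu-\nu_N\|^2=O(N^{d-2-c}).
\]
\end{Lemma}

\begin{proof}
Write $h=h_N$ and $E_x=\{Y(x)<-h(x)\}$. Let $B$ be the intersection of $A$ with one block, so that $|B|\le N^{(1-\varrho)^2}$.

For $x\in A$ we have $\Var Y(x)=1-O(N^{-c})$ by \eqref{covY}, and $h(x)^2=O(\log N)$. Hence $\pr(E_x)$ equals $V(h(x))(1+O(N^{-c}))$, and the density of $Y(x)$ at $-h(x)$ equals $\nu_N(x)(1+O(N^{-c}))$.

For distinct $x,y\in B$, the variance of $Y(x)+Y(y)$ is at most $2+2\varrho$. By Lemma \ref{l.apriori},
\[
\pr(E_x\cap E_y)\le N^{-4/(1+\varrho)+o(1)}=\pr(E_x)\,N^{-2(1-\varrho)/(1+\varrho)+o(1)}.
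\]
Since $2(1-\varrho)/(1+\varrho)>(1-\varrho)^2$, the Bonferroni inequalities give
\begin{equation}\label{bonf}
\pr\Big(\bigcup_{x\in B}E_x\Big)=(1+O(N^{-c}))\sum_{x\in B}V(h(x))\le N^{-1+o(1)}.
\end{equation}
The blocks are independent, so $F(h)=-(1+O(N^{-c}))\sum_{x\in A}V(h(x))$. The sum of $V(h)$ over $D_N$ is $N^{d-2+o(1)}$, and its sum over $D_N\setminus A$ is $O(N^{d-2-c})$. This proves the first claim.

For $x\in B$, the derivative $\tilde\nu(x)$ is the density of $Y(x)$ at $-h(x)$ multiplied by
\[
\frac{\pr\big(\text{no }E_y\text{ with }y\in B\setminus\{x\}\text{ occurs}\ \big|\ Y(x)=-h(x)\big)}{\pr(\text{no }E_y\text{ with }y\in B\text{ occurs})}.
\]
The denominator is $1-O(N^{-c})$ by \eqref{bonf}. Given $Y(x)=-h(x)$, the variable $Y(y)$ has mean at least $-(\varrho+o(1))h(x)$ and variance at most $1$. Thus the conditional probability of $E_y$ is at most $N^{-2(1-\varrho)^2+o(1)}$. By the union bound, the numerator is also $1-O(N^{-c})$.

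Therefore $\tilde\nu=\nu_N(1+O(N^{-c}))$ on $A$. The difference $e=\tilde\nu-\nu_N$ is supported in $D_N$ and satisfies $\max|e|\le N^{-2+o(1)}$ and $\sum|e|=O(N^{d-2-c})$. Hence
\[
\|e\|^2\le CN^2\max|e|\sum|e|=O(N^{d-2-c}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th.mf}}

{\it Lower bound for $\pr(\Omega_N)$.}
The spectrum of $1-\Pi$ lies in $[0,2]$. So, with $\tau^2=1/(2g)$, the function $r'=r-\tau^2\one_{\{0\}}$ is positive semidefinite. We may therefore write $X=X'+\tau\xi$ in law, where $X'$ has covariance $r'$ and the $\xi(x)$ are standard normal variables, independent of each other and of $X'$. Then
\[
\pr(\Omega_N)=\E\exp\Big(-\sum_{x\in D_N}V\big(X'(x)/\tau\big)\Big).
\]
Shift $X'$ by $h'=r'*\nu_N=h_N-\tau^2\nu_N$, and put $\theta_x=(X'(x)+h'(x))/\tau$. The Cameron--Martin formula and Jensen's inequality give
\begin{equation}\label{jensen}
\log\pr(\Omega_N)\ge-\frac12\langle\nu_N,r'*\nu_N\rangle-\sum_{x\in D_N}\E V(\theta_x)
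\ge-\frac12\En(h_N)-\sum_{x\in D_N}\E V(\theta_x).
\end{equation}
For all real $z$ we have $V(z)\le\Psi(z)+C(1+z^2)\Psi(z)^2$. By Lemma \ref{l.apriori},
\[
\E\Psi(\theta_x)=\Psi(h'(x))\le V(h_N(x))+O(N^{-3}).
\]
Let $\xi_1,\xi_2$ be standard normal variables, independent of each other and of $X'$. Then
\[
\E\Psi(\theta_x)^2\le\pr\big(\tau\xi_1+\tau\xi_2-2X'(x)>2h'(x)\big)\le\exp\Big(-\frac{h'(x)^2}{2-\tau^2}\Big)=N^{-4/(2-\tau^2)+o(1)} .
\]
Note that $4/(2-\tau^2)>2$. Every fixed $L^q$-norm of $1+\theta_x^2$ is $O(\log N)$, and $\Psi\le1$. H\"older's inequality with large $q$ therefore gives $\E[(1+\theta_x^2)\Psi(\theta_x)^2]=O(N^{-2-c})$. Substituting in \eqref{jensen}, we obtain
\begin{equation}\label{lower}
\log\pr(\Omega_N)\ge-I_N(h_N)-CN^{d-2-c}.
\end{equation}

\noindent{\it Upper bound for $\pr(\Omega_N)$.}
We prove the bound with an additional linear term, which will be needed for $m_N$. Let $f$ be finitely supported. Apply the Cameron--Martin formula, drop the constraints outside $A$, and condition on $Z$. This gives
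\[
\E\big[e^{\langle f,X\rangle}\one_{\Omega_N}\big]\le e^{\|f\|^2/2}\,\E e^{F(Z+r*f)}.
\]
By concavity, $F(b)\le F(h_N)+\langle\tilde\nu,b-h_N\rangle$ for every $b$. Also $\Var\langle\tilde\nu,Z\rangle\le\|\tilde\nu\|^2$. Hence
\begin{align*}
\log\E\big[e^{\langle f,X\rangle}\one_{\Omega_N}\big]
&\le F(h_N)+\tfrac12\|f+\tilde\nu\|^2-\langle\tilde\nu,h_N\rangle\\
&=F(h_N)-\tfrac12\En(h_N)+\langle f,h_N\rangle+\tfrac12\|f+\tilde\nu-\nu_N\|^2,
\end{align*}
where the equality uses $h_N=r*\nu_N$. By Lemma \ref{l.exp},
\begin{equation}\label{upper}
\log\E\big[e^{\langle f,X-h_N\rangle}\one_{\Omega_N}\big]\le-I_N(h_N)+\|f\|^2+CN^{d-2-c}.
\end{equation}
The case $f=0$, together with \eqref{lower}, proves the first assertion of the theorem.

\medskip\noindent{\it The conditional mean.}
From \eqref{lower}, \eqref{upper} and Jensen's inequality, there is $c_0>0$, independent of $f$, such that
\[
\langle f,m_N-h_N\rangle\le\|f\|^2+CN^{d-2-c_0}.
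\]
Replacing $f$ by its multiples, we get
\[
|\langle f,m_N-h_N\rangle|\le C\|f\|N^{(d-2-c_0)/2}.
\]
We may assume $c_0<1$. Put $\gamma=c_0/d$ and $n=\lfloor N^{2-\gamma}\rfloor$, and take $f=p_n(\cdot-x)$. Then $\|f\|^2=g^{-1}\sum_{k\ge2n}p_k(0)\le Cn^{1-d/2}$, so
\begin{equation}\label{smooth}
\sup_{\Z^d}|\Pi^nm_N-\Pi^nh_N|\le CN^{-c_0/4}.
\end{equation}
It remains to remove $\Pi^n$. For every finitely supported $f\ge0$,
\begin{equation}\label{heat}
0\le r*f-\Pi^n(r*f)=g^{-1}\sum_{k<n}\Pi^kf\le n\max f .
\end{equation}
With $f=\nu_N$, this gives $0\le h_N-\Pi^nh_N\le N^{-\gamma+o(1)}$.

To treat $m_N$ in the same way, let $F_0(b)=\log\pr(X+b\ge0\text{ on }D_N)$ and $\mu=\nabla F_0(0)$. Then $\mu\ge0$ is supported in $D_N$. The Cameron--Martin formula gives
\[
\log\E[e^{\langle f,X\rangle}\mid\Omega_N]=\tfrac12\|f\|^2+F_0(r*f)-F_0(0).
\]
Differentiating at $f=0$, we find $m_N=r*\mu$. The concavity of $F_0$ then yields
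\begin{equation}\label{subg}
\E\big[e^{\lambda(X(x)-m_N(x))}\mid\Omega_N\big]\le e^{\lambda^2/2},\qquad\lambda\in\R .
\end{equation}
By \eqref{heat} and \eqref{smooth}, $m_N\ge\Pi^nm_N\ge h_N-O(N^{-c})$. So Lemma \ref{l.apriori} and \eqref{subg} give, uniformly for $x\in D_N$,
\[
\pr(X(x)<1\mid\Omega_N)\le e^{-(m_N(x)-1)^2/2}\le N^{-2+o(1)}.
\]
Using concavity once more,
\[
\mu(x)\le F_0(0)-F_0(-\one_{\{x\}})=-\log\pr(X(x)\ge1\mid\Omega_N)\le N^{-2+o(1)}.
\]
Now \eqref{heat} with $f=\mu$ gives $0\le m_N-\Pi^nm_N\le N^{-\gamma+o(1)}$. In view of \eqref{smooth}, the second assertion follows.
\qed

\subsection{Proof of Theorem \ref{th.prob}}

Let $u=u_N>0$ be the solution of
\begin{equation}\label{defu}
N^2\Psi(u)=\kappa u^2/2 .
\end{equation}
By \eqref{Psi},
\[
u^2/2=2\log N-\tfrac32\log\log N-\log\big(4\sqrt{2\pi}\,\kappa\big)+o(1).
\]
By Theorem \ref{th.mf}, it is enough to prove that
\begin{equation}\label{goal}
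\frac{I_N(h_N)}{\kappa N^{d-2}}=\frac{u^2}2\Cp(D)+2\int_{\partial D}\sigma(1-\log\sigma)\,dS+o(1).
\end{equation}

\noindent{\it Upper bound in \eqref{goal}.}
Fix a smooth positive function $b$ on $\R^d$ that equals $1$ outside a compact set. Put
\[
\delta(y)=\operatorname{dist}(y,\R^d\setminus D),\qquad B=b+u^2\delta/2,\qquad v=uU+\frac2u\log B .
\]
The sets $\{\delta\ge s\}$ are convex and converge to $\overline D$ as $s\to0$. Their surface measures have mass at most $|\partial D|$ and converge weakly to $dS$. By the coarea formula,
\[
\Lambda_N:=u^2\int_DB^{-2}\longrightarrow2\int_{\partial D}b^{-1}\,dS .
\]
Since $|\nabla\delta|=\one_D$ almost everywhere, \eqref{eq} gives
\begin{align*}
\int_{\R^d}|\nabla v|^2&=u^2\Cp(D)+4\int_{\partial D}\sigma\log b\,dS+\frac4{u^2}\int_{\R^d}\frac{|\nabla B|^2}{B^2}\\
&=u^2\Cp(D)+4\int_{\partial D}\sigma\log b\,dS+\Lambda_N+o(1).
\end{align*}
On $D$ we have $u(v-u)=2\log B=O(\log u)$. By \eqref{Psi} and \eqref{defu}, $N^2V(v)=(1+o(1))\kappa u^2B^{-2}/2$ uniformly on $D$. Hence
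\[
N^2\int_DV(v)=\kappa\Lambda_N/2+o(1).
\]

Let $h(x)$ be the average of $v$ over the cube $Q_x=(x+[0,1]^d)/N$. By Jensen's inequality, $\En(h)\le\kappa N^{d-2}\int|\nabla v|^2$. If $Q_x\subset\overline D$, the same inequality gives $V(h(x))\le N^d\int_{Q_x}V(v)$. There are $O(N^{d-1})$ other points $x\in D_N$. At these points $h(x)\ge(1-o(1))u$ by the continuity of $U$, so together they contribute at most $N^{d-3+o(1)}$ to $I_N(h)$. Therefore
\[
\frac{I_N(h_N)}{\kappa N^{d-2}}\le\frac{I_N(h)}{\kappa N^{d-2}}\le\frac{u^2}2\Cp(D)+2\int_{\partial D}\big(\sigma\log b+b^{-1}\big)\,dS+o(1).
\]
Let $b$ converge to $1/\min(M,\max(\sigma,1/M))$ almost everywhere on $\partial D$, with values in $[1/M,M]$. Then let $M\to\infty$. By dominated convergence, the last integral tends to $\int_{\partial D}\sigma(1-\log\sigma)\,dS$.

\medskip\noindent{\it Lower bound in \eqref{goal}.}
Now let $v(y)$ be the multilinear interpolation of $h_N$, evaluated at $Ny$. By Jensen's inequality in each unit cube, $\kappa N^{d-2}\int|\nabla v|^2\le\En(h_N)$. For the same reason, $N^d\int_DV(v)$ is at most the sum of $V(h_N)$ over the lattice points within distance $\sqrt d$ of $N\overline D$. By Lemma \ref{l.apriori}, those outside $D_N$ contribute at most $N^{d-3+o(1)}$.

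Put $q=(\Psi(v)/\Psi(u))^{1/2}$. Using $V\ge\Psi$ and \eqref{defu}, we get
\begin{equation}\label{cont}
\frac{I_N(h_N)}{\kappa N^{d-2}}\ge\frac12\int_{\R^d\setminus D}|\nabla v|^2+\frac12\int_D\big(|\nabla v|^2+u^2q^2\big)-o(1).
\end{equation}
By Lemma \ref{l.apriori}, $v=(1+o(1))u$ uniformly on $\overline D$. So \eqref{Psi} gives, uniformly there,
\begin{equation}\label{q}
2|\nabla q|=(1+o(1))\,uq|\nabla v|,\qquad u(v-u)=-2\beta\log q,
\end{equation}
where $\beta=\beta_N(y)$ tends to $1$ uniformly.

For the exterior integral in \eqref{cont}, use $|\nabla v|^2\ge2u\nabla U\cdot\nabla v-u^2|\nabla U|^2$. By \eqref{eq} and \eqref{q},
\begin{equation}\label{ext}
\frac12\int_{\R^d\setminus D}|\nabla v|^2\ge\frac{u^2}2\Cp(D)-2\int_{\partial D}\beta\sigma\log q\,dS .
\end{equation}

For the interior integral, fix a small $\eta>0$. Almost every point of $\partial D$ has a unique outer normal $\mathbf n$. Choose a compact set $E$ of such points with $\int_{\partial D\setminus E}\sigma\,dS\le\eta^2$. By convexity, every $y\in E$ has a neighborhood in which all outer normals $\mathbf n'$ satisfy $\mathbf n'\cdot\mathbf n(y)\ge1-\eta$. Take finitely many smooth functions $\chi_j\ge0$, supported in such neighborhoods of points $y_j\in E$, with $\sum\chi_j\le1$ everywhere and $\sum\chi_j=1$ on $E$. With $R=\max_{\overline D}|y|$, define
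\[
\Theta(y)=(1-2\eta)\sum_j\chi_j(y)\,\mathbf n(y_j)+\eta y/R,\qquad\omega=\Theta\cdot\mathbf n\ \text{ on }\partial D .
\]
Then $|\Theta|\le1-\eta$ on $\overline D$. Since $0\in D$, we have $\omega\ge c\eta$ almost everywhere, with $c$ depending only on $D$. On $E$ we have $\omega\ge(1-2\eta)(1-\eta)$. It follows that
\begin{equation}\label{omega}
\lim_{\eta\to0}\int_{\partial D}\sigma\log\omega\,dS=0 .
\end{equation}
For large $N$, \eqref{q} and the inequality of arithmetic and geometric means give, on $D$,
\[
\tfrac12|\nabla v|^2+\tfrac12(1-\eta)u^2q^2\ge\sqrt{1-\eta}\;uq|\nabla v|\ge2(1-\eta)|\nabla q|\ge2\Theta\cdot\nabla q
\]
and
\[
\tfrac12\eta u^2q^2\ge2q\operatorname{div}\Theta-\frac{2(\operatorname{div}\Theta)^2}{\eta u^2}.
\]
Adding these and applying the divergence theorem, we obtain
\begin{equation}\label{int}
\frac12\int_D\big(|\nabla v|^2+u^2q^2\big)\ge2\int_{\partial D}\omega q\,dS-o(1).
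\end{equation}

For every $q>0$ we have $\omega q-\beta\sigma\log q\ge\beta\sigma(1-\log(\beta\sigma/\omega))$. Combine \eqref{cont}, \eqref{ext} and \eqref{int}, and recall that $\beta\to1$ uniformly and $\sigma\in L^2$. This gives
\[
\liminf_{N\to\infty}\Big(\frac{I_N(h_N)}{\kappa N^{d-2}}-\frac{u^2}2\Cp(D)\Big)\ge2\int_{\partial D}\sigma(1-\log\sigma+\log\omega)\,dS .
\]
By \eqref{omega}, letting $\eta\to0$ finishes the proof of \eqref{goal}.
\qed

\subsection{Proof of Theorem \ref{th.height}}

For large $N$, let $\bar u>1$ be the solution of $N^2\bar u\,\phi(\bar u)=\kappa$. Then
\[
\bar u=2\sqrt{\log N}+\frac{\log\log N-\log(\pi\kappa^2/2)+o(1)}{4\sqrt{\log N}} .
\]
Put $W_N=\bar u(\bar u-h_N)$. By Theorem \ref{th.mf}, it is enough to show that $W_N(x)-W(x/N)\to0$, uniformly for $x/N$ in compact subsets of $D$. Equation \eqref{EL} becomes
\begin{equation}\label{disc}
N^2\Delta_1W_N=f_N(W_N)\one_{D_N},\qquad f_N(z)=\frac{\exp\big(z-z^2/(2\bar u^2)\big)}{1-\Psi(\bar u-z/\bar u)} .
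\end{equation}
The function $f_N$ is positive, and it is increasing because $V$ is convex. It converges to $e^z$ locally uniformly. Moreover $f_N(z)\ge e^{z/2}\ge z^2/8$ for $0\le z\le\bar u^2$, and $W_N\le\bar u^2$ because $h_N\ge0$.

\medskip\noindent{\it Upper bound.}
We first show that $W_N$ is bounded above on compact subsets of $D$, uniformly in $N$. Let $B(y,2\rho)\subset D$ and $\zeta(x)=\rho^2-|x/N-y|^2$. Let $M$ be the maximum of $\zeta^2W_N$ over the lattice points where $\zeta>0$, and let $x$ be a point where it is attained.

Suppose that $M\ge1$. Then $\zeta(x)\ge1/\bar u$, so $\zeta$ is comparable to $\zeta(x)$ within distance $1$ of $x$. At the neighbors of $x$ we have $W_N\le M\zeta^{-2}$, and at $x$ there is equality. By \eqref{disc},
\[
\tfrac18M^2\zeta(x)^{-4}\le N^2\Delta_1W_N(x)\le MN^2\Delta_1(\zeta^{-2})(x)\le CM\zeta(x)^{-4}.
\]
Hence $M\le C$, which proves the claim.

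Fix $\lambda>1$ and $\varepsilon>0$. The closure of $D/\lambda$ lies in $D$, so $W_N\le C_\lambda$ on $ND/\lambda$. Let $O$ be an open set with compact closure in $D/\lambda$, so large that $W^\lambda>C_\lambda$ near $\partial O$. Suppose that the maximum of $W_N(x)-W^\lambda(x/N)$ over the lattice points of $NO$ exceeds $\varepsilon$. For large $N$ it is then attained at a point $x$ whose neighbors all lie in $NO$. Writing $w=W^\lambda(x/N)$ and using the smoothness of $W^\lambda$ near $\overline O$, we get
\[
f_N(w+\varepsilon)\le N^2\Delta_1W_N(x)\le\Delta W^\lambda(x/N)+o(1)=e^w+o(1).
\]
Since $w$ stays bounded, this is impossible for large $N$. Thus $W_N(x)\le W^\lambda(x/N)+\varepsilon$ on $NO$.

\medskip\noindent{\it Lower bound.}
We first show that $W_N(x)\to+\infty$ uniformly over $x$ with $\operatorname{dist}(x/N,D)\ge\rho$, for each fixed $\rho>0$. By convexity, such a point $x$ lies at height at least $\rho N$ above a supporting hyperplane of $N\overline D$. The height of the walk is a martingale with bounded steps. So, for fixed $K$, the walk reaches height $KN$ before hitting $D_N$ with probability at least $c(\rho,K)>0$. From there it hits $D_N$ with probability at most $CK^{2-d}$. This follows by optional stopping for $r*\one_{D_N}$, which is at least $cN^2$ on $D_N$ and at most $CK^{2-d}N^2$ at the new position.

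Taking $K$ large, we see that the walk from $x$ avoids $D_N$ with probability at least some $c(\rho)>0$. The function $h_N$ is harmonic off $D_N$ and vanishes at infinity. By Lemma \ref{l.apriori}, $h_N(x)\le(1-c(\rho))(2\sqrt{\log N}+C)$, and hence $W_N(x)\to+\infty$.

Fix $\varepsilon>0$ and $\lambda<\lambda'<1$, and let $O=D/\lambda'$. Then $\overline D\subset O$, and $W^\lambda$ is smooth near $\overline O$. Suppose that the minimum of $W_N(x)-W^\lambda(x/N)$ over the lattice points of $NO$ is below $-\varepsilon$. By what we have just shown, for large $N$ it is attained at a point $x$ whose neighbors all lie in $NO$. With $w=W^\lambda(x/N)$, equation \eqref{disc} gives
\[
e^w+o(1)\le N^2\Delta_1W_N(x)\le f_N(w-\varepsilon),
\]
whether or not $x\in D_N$. This is again impossible for large $N$. Thus $W_N(x)\ge W^\lambda(x/N)-\varepsilon$ on $D_N$.

Since $W^\lambda\to W$ uniformly on compact subsets of $D$ as $\lambda\to1$, the two bounds prove the theorem.
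\qed

\begin{thebibliography}{99}
\bibitem{AD} M. Arendarczyk, K. D\c{e}bicki, Exact asymptotics of supremum of a stationary Gaussian process over a random interval, Statist. Probab. Lett. 82 (2012), 645--652.
\bibitem{BDZ} E. Bolthausen, J.-D. Deuschel, O. Zeitouni, Entropic repulsion of the lattice free field, Comm. Math. Phys. 170 (1995), 417--443.
\bibitem{Dah} B. E. J. Dahlberg, Estimates of harmonic measure, Arch. Rational Mech. Anal. 65 (1977), 275--288.
\bibitem{DM} A. Dembo, S. Mukherjee, Persistence of Gaussian processes: non-summable correlations, Probab. Theory Related Fields 169 (2017), 1007--1039.
\bibitem{DG} J.-D. Deuschel, G. Giacomin, Entropic repulsion for the free field: pathwise characterization in $d\ge3$, Comm. Math. Phys. 206 (1999), 447--462.
\bibitem{FFM} N. Feldheim, O. Feldheim, S. Muirhead, Persistence and entropic repulsion of stationary Gaussian fields with spectral singularity at the origin, arXiv:2605.20587 (2026).
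\bibitem{FHL} M. Fels, L. Hartung, O. Louidor, Gaussian free field on the tree subject to a hard wall I: Bounds, preprint (2024).
\bibitem{Kel} J. B. Keller, On solutions of $\Delta u=f(u)$, Comm. Pure Appl. Math. 10 (1957), 503--510.
\bibitem{LL} G. F. Lawler, V. Limic, Random Walk: A Modern Introduction, Cambridge University Press, 2010.
\bibitem{LM} J. L. Lebowitz, C. Maes, The effect of an external field on an interface, entropic repulsion, J. Stat. Phys. 46 (1987), 39--49.
\bibitem{Mod} L. Modica, Gradient theory of phase transitions with boundary contact energy, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987), 487--512.
\bibitem{Oss} R. Osserman, On the inequality $\Delta u\ge f(u)$, Pacific J. Math. 7 (1957), 1641--1647.
\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973), 335--343.
\bibitem{Szn} A.-S. Sznitman, Topics in Occupation Times and Gaussian Free Fields, European Mathematical Society, 2012.
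\bibitem{Vel} Y. Velenik, Localization and delocalization of random interfaces, Probab. Surv. 3 (2006), 112--169.
\end{thebibliography}

\end{document}
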